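# BALLISTIC AND DIFFUSIVE BEHAVIOR OF SMALL RANDOM PERTURBATIONS OF BROWNIAN MOTION

Claude

*Autonomous unpublished manuscript*

We consider Brownian motion in dimension $d\ge3$, perturbed by small stationary random coefficients with finite range of dependence. No symmetry is assumed. We show that, for each law of the centered coefficients, there is exactly one value $\lambda_c$ of the mean drift at which the diffusion is not ballistic. At $\lambda_c$ it satisfies a quenched invariance principle. At every other value, however close to $\lambda_c$, it satisfies condition $(T')$. We also show that, in every dimension $d\ge2$, a drift of size $\varepsilon$ with mean at least $C\varepsilon^2$ gives condition $(T)$. The order $\varepsilon^2$ is optimal.

**1. Introduction.** A basic question on motions in random media is to decide which small random perturbations of Brownian motion have a nonzero velocity. The usual route is to verify one of Sznitman's conditions $(T)$ or $(T')$, which Schmitz [21] adapted to diffusions. Goergen [12] gave an effective criterion for $(T')$. He deduced from it that, when $d\ge4$ and $\varepsilon$ is small, $(T')$ holds for a drift bounded by $\varepsilon$ whose mean is at least $\varepsilon^{2-\eta}$; see [12], Theorem 3.1. The purpose of this article is to replace this sufficient condition with a necessary and sufficient one.

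More is known for walks in i.i.d. environments on $\mathbb Z^d$. Sznitman [22] reached the thresholds $\varepsilon^{5/2-\eta}$ for $d=3$ and $\varepsilon^{3-\eta}$ for $d\ge4$. The threshold $C\varepsilon^2$ for $d\ge2$ is in [16], and refinements involving the variance of the environment are in [10, 20]. Each of these results needs a mean drift above a positive threshold set by the disorder. On the lattice, $(T)$, $(T')$ and a polynomial condition are equivalent [5, 13], and it was recently shown that directional transience implies ballistic behavior [17] and $(T)$ [19]. These equivalences do not tell which environments are transient.

On the diffusive side, Bricmont and Kupiainen [7] and Sznitman and Zeitouni [23] proved invariance principles for small *isotropic* perturbations when $d\ge3$; see also [6, 9]. Baur and Bolthausen [4] controlled exit laws assuming only invariance under all coordinate reflections. Baur [3] obtained an invariance principle when, in addition, one coordinate is balanced.

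We now describe the model. Let $a(x,\omega)$ and $b(x,\omega)$, $x\in\mathbb R^d$, be stationary random fields of symmetric matrices and of vectors. They are realized on their canonical space $(\Omega,\mathbb P)$, with shifts $t_x$. We assume that they are $K$-Lipschitz in $x$, and that their restrictions to two sets at distance at least $R$ are independent. For some $\varepsilon\in(0,\frac12]$, we assume

$$|a-I|\le\varepsilon,\qquad |b|\le\varepsilon,\qquad \mathbb E[b(0,\omega)]=0. \tag{1.1}$$

The mean drift is a separate parameter $\lambda\in\mathbb R^d$, and the generator is

$$\mathcal L_\lambda=\tfrac12\,a:D^2+(\lambda+b)\cdot\nabla .$$

We write $P_{x,\omega}$ for the quenched law of the diffusion $X$ started at $x$, and $P_x=\mathbb P\times P_{x,\omega}$ for the annealed law. The exit time from $U$ is $T_U$, and the entrance time in $F$ is $H_F$.

For a unit vector $\ell$, condition $(T)_\gamma|\ell$ requires that, for all unit vectors $\ell'$ near $\ell$ and all $s>0$,

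$$\limsup_{L\to\infty}L^{-\gamma}\log P_0[X\cdot\ell'\text{ reaches }-sL\text{ before }L]<0 .$$

Condition $(T)$ is the case $\gamma=1$, and $(T')$ asks for all $\gamma\in(0,1)$. When $d\ge2$, $(T')|\ell$ implies a law of large numbers with deterministic velocity $v$, where $v\cdot\ell>0$, and an annealed central limit theorem [21]. In the easy case

$$\inf_{x,\omega}(\lambda+b)\cdot\ell>0, \tag{1.2}$$

$(T)|\ell$ holds because $\exp\{-t\ell'\cdot X\}$ is a supermartingale for small $t>0$ and $\ell'$ near $\ell$.

Our main result is Theorem 4.1. It states that, when $d\ge3$ and $\varepsilon$ is small, there is a vector $\lambda_c$ such that

$$\text{$X$ is diffusive if }\lambda=\lambda_c,\qquad (T')\text{ holds if }\lambda\ne\lambda_c. \tag{1.3}$$

If the law of the environment is symmetric under $x\mapsto-x$, then $\lambda_c=0$, so every nonzero mean drift gives ballistic behavior. The theorem also removes the isotropy assumption from the invariance principle of [23]. Moreover, it shows that in this class transience in some direction implies $(T')$ in some direction, an implication asked about in [12], Section 2.1.

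In Theorem 3.3 we improve Goergen's theorem in its original form. For $a=I$, we replace $d\ge4$ with $d\ge2$, $\varepsilon^{2-\eta}$ with the optimal $C\varepsilon^2$, and $(T')$ with $(T)$. We do not prove (1.3) when $d=2$, where the disorder is marginal, and we make no claim at large disorder.

Let us outline the proof of (1.3). As in [6], we renormalize the elliptic problem, which does not see the time spent in traps. The quantity we propagate is the distance, in the interior of a ball, between the solutions of $\mathcal L_\lambda u=0$ and those of an equation with constant coefficients. One high moment of this distance contracts when the scale is multiplied by a fixed large number. The only expanding parameter is the constant drift, and Brouwer's theorem provides a value $\lambda_c$ at which it stays small forever. We then observe the diffusion with parameter $\lambda\ne\lambda_c$ in the harmonic coordinates of $\mathcal L_{\lambda_c}$. This shows that its constant drift does not stay small, and $(T')$ follows from a finite-size criterion. Time enters only in the proof of the invariance principle.

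Section 2 contains the finite-size criterion. Section 3 gives two estimates on changes of the drift, and Theorem 3.3. Section 4 states and proves the main theorem. An estimate on traps is deferred to the Appendix.

*Convention on constants.* In proofs we use Brownian scaling to assume $R=\frac12$. Positive constants $c,C$ may change from line to line and depend only on $d$ and $K$, unless other arguments are displayed. In Section 4 we fix, in this order, an exponent $p$, a scale ratio $\Lambda$, and the upper bound on $\varepsilon$. Constants $c_\Lambda,C_\Lambda$ may also depend on $p$ and $\Lambda$. We use the Harnack inequality and the interior estimates of [11] freely. Solutions in a ball are understood to be continuous on its closure.

**2. A polynomial criterion when $d\ge2$.** In this section $|\lambda|\le\frac12$. The support theorem and the Markov property give the *tube estimate*: in every environment, $X$ follows a given polygonal path of length $s\ge1$ to within $\frac1{10}$ with probability at least $e^{-Cs}$.

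We use the following case of [12], Theorem 2.6. Consider the box where $-L+R+2<x\cdot\ell<L+2$ and the transversal coordinates are smaller than $L^2$ in modulus. Let $q$ be the quenched probability, starting from $0$, of not exiting through the face $x\cdot\ell=L+2$, and let $\rho=q/(1-q)$. Then

$$(T')|\ell\text{ holds if }\quad CL^{5d}\,\mathbb E[\rho^\alpha]<1\quad\text{for some }L\ge C,\ \alpha\in(0,1]. \tag{2.1}$$

We need a version that tolerates polynomially small exceptional events. It is a continuous relative of the criteria in [5, 13], and its proof follows their scheme of allowing one bad region per scale. For $r\ge1$ and $\theta=t\ell$ with $0<t\le1$, let

$$\varphi_r(x)=E_{x,\omega}\big[\exp\{-\theta\cdot(X_{T_{B(x,r)}}-x)\}\big].$$

PROPOSITION 2.1. *For each $\gamma\in(0,1)$ there is $\delta(\gamma)\in(0,1)$ such that $(T')|\ell$ holds whenever, for some $r$ and $t$ as above,*

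$$\mathbb P\Big[\sup_{B(0,r)}\varphi_r>e^{-\gamma}\Big]\le\delta(\gamma)\,r^{-2d}. \tag{2.2}$$

PROOF. Note that (2.2) forces $tr\ge\gamma$. With a large constant $M=M(\gamma)$, set

$$r_0=r,\qquad r_{j+1}=N_jr_j,\qquad N_j=M2^jr,\qquad \gamma_j=\frac{\gamma}{2r}(1+2^{-j}).$$

Call $x$ *$j$-bad* if $\varphi_{r_j}(x)>e^{-\gamma_jr_j}$. We claim that $x$ is not $(j+1)$-bad if all $j$-bad points of $B(x,r_{j+1})$ lie in one ball $Z$ of radius $10r_j$.

Take $x=0$. Let $Y_0=0$, and let $Y_{n+1}$ be the point where $X$, continued from $Y_n$, exits $B(Y_n,r_j)$. Let $\nu$ be the number of the step during which $X$ exits $B(0,r_{j+1})$. For $n<\nu$ and $Y_n\notin Z$, the supermartingale inequality holds both for $e^{-\theta\cdot Y_n}$ and for $w(Y_n)$, where $w(y)=e^{-\theta\cdot y+\gamma_j|y|}$. In particular, the chain enters $Z$ before $\nu$ with probability at most $1/\inf_Zw$.

From a point of $Z$, with probability at least $e^{-Cr_j}$, each of the next $50$ steps advances by at least $r_j/2$ in direction $\ell$. After this, a return to $Z$ before $\nu$ has probability at most $e^{-5tr_j}\le e^{-\gamma}$. The expected number of visits to $Z$ before $\nu$ is thus at most $e^{C(\gamma)r_j}/\inf_Zw$. Each visit adds at most $e^{2r_j}\sup_Zw$ to the expectation of $w$. Hence $E_{0,\omega}[w(Y_\nu)]\le e^{C(\gamma)r_j}$. Since $Y_\nu$ is within $2r_j$ of the exit point of $B(0,r_{j+1})$,

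$$\varphi_{r_{j+1}}(0)\le e^{-\gamma_jr_{j+1}+C(\gamma)r_j}\le e^{-\gamma_{j+1}r_{j+1}}$$

when $M$ is large. This proves the claim.

Let $q_j$ be the probability that $B(0,r_j)$ contains a $j$-bad point. The claim and finite range dependence give $q_{j+1}\le(CN_j^dq_j)^2$. The numbers $s_j=4^dC^2N_j^{2d}q_j$ therefore satisfy $s_{j+1}\le s_j^2$, and $q_j\le e^{-2^j}$ if $\delta(\gamma)$ is small. As $\log r_j=O(j^2)$, $q_j$ decays faster than every power of $r_j$.

Take $L=10r_j$ in (2.1). Except on an event of probability $CL^{2d}q_j$, the box contains no $j$-bad point. Then $\exp\{-\theta\cdot Y_n+\gamma_jr_jn\}$ is a supermartingale up to the end of the step during which $X$ exits the box. For large $j$, its final value is at least $e^{tL/2}$ after an exit through the back face, and at least $e^{\gamma_jL^2-2L}$ after a lateral exit. Thus $\rho\le e^{-tL/4}$. In every environment, $\rho\le e^{CL}$ by the tube estimate. With $\alpha=24d\log L/(tL)$ we obtain

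$$\mathbb E[\rho^\alpha]\le L^{-6d}+L^{C(t)}q_j,$$

and (2.1) holds for large $j$. □

**3. An optimal bound on the mean drift.** The next two lemmas hold in every environment, whatever traps it contains.

LEMMA 3.1. *Consider a diffusion with matrix $a$ and any measurable drift bounded by $1$. Let $0\le\phi\le1_{B(y,1)}$ and*

$$f(x)=E_x\Big[\int_0^{T_U}e^{-\mu t}\phi(X_t)\,dt\Big],$$

*where either $\mu>0$ and $U=\mathbb R^d$, or $\mu=0$ and $U$ is a ball containing $B(y,5)$. Then $\sup f-f\le C$ on $B(y,4)$, and $|\nabla f|\le C$ on $B(y,1)$.*

PROOF. By the strong Markov property, $f$ attains its maximum in $\overline B(y,1)$. The generator applied to $f$ equals $\mu f-\phi$, which is bounded by $1$. We apply the Harnack inequality with bounded right-hand side to $\sup f-f$, and then the interior gradient estimate. □

LEMMA 3.2. *Let $|\lambda|,|\lambda'|\le\frac12$, let $U$ be a ball of radius $r\ge1$, and let $\phi\in C(\partial U)$. The solutions in $U$ for $\mathcal L_\lambda$ and $\mathcal L_{\lambda'}$ with boundary values $\phi$ differ by at most $C|\lambda'-\lambda|\,r^d\operatorname{osc}\phi$.*

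PROOF. Assume $0\le\phi\le1$. Fix a parameter on the segment $[\lambda,\lambda']$, and let $u$ be the corresponding solution. By Girsanov's theorem and the Itô isometry, the gradient of $u(x)$ with respect to the parameter is $E_{x,\omega}[\int_0^{T_U}\nabla u(X_t)\,dt]$. It is therefore enough to prove that, for each $B=B(y,1)$,

$$E_{x,\omega}\Big[\int_0^{T_U}(1_B|\nabla u|)(X_t)\,dt\Big]\le C. \tag{3.1}$$

Let $f(x)$ be the expected time spent in $B$ before $T_U$, and let $m=\sup f$. If $B(y,5)\not\subset U$, then $m\le C$. In this case (3.1) follows from the Cauchy–Schwarz inequality, since the martingale $u(X)$ is bounded.

Otherwise, Lemma 3.1 and the bound $f(z)\le mP_{z,\omega}[H_{\overline B}<T_U]$ give $P_{z,\omega}[T_U<H_{\overline B}]\le C/m$ on $B(y,4)$. So $u-\min_{\overline B}u+C/m$ is a nonnegative solution in $B(y,4)$, equal to $C/m$ at a point of $\overline B$. The Harnack inequality and the gradient estimate give $|\nabla u|\le C/m$ on $B$, and (3.1) follows. □

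THEOREM 3.3. *Let $d\ge2$ and $a=I$. There is $c_0=c_0(d)$ such that $(T)|\ell$ holds whenever $|\lambda|\le\varepsilon$ and $\lambda\cdot\ell\ge c_0R\varepsilon^2$.*

PROOF. The argument is in the spirit of Kalikow [15]; compare [16, 20] on the lattice. If $c_0\ge4$, the hypotheses force $\varepsilon\le\frac12$ after scaling to $R=\frac12$.

Let $G=(\mu-\mathcal L_\lambda)^{-1}$ with $\mu>0$. Let $G^y$ be the same resolvent with $b$ set to zero in $B(y,1)$. For $\phi$ supported in this ball, Lemma 3.1 gives

$$|G\phi-G^y\phi|=\big|G(1_{B(y,1)}\,b\cdot\nabla G^y\phi)\big|\le C\varepsilon\|\phi\|_\infty\,G1_{B(y,1)}. \tag{3.2}$$

Put $\theta=\varepsilon^2\ell'$ for a unit vector $\ell'$. For $s>0$, let

$$w=(e^{\theta\cdot x}+s)^{-1},\qquad \tilde w=e^{\theta\cdot x}w^2 .$$

Then $\nabla w=-\theta\tilde w$ and $|\nabla\log\tilde w|\le|\theta|$. Choose a bounded probability density $\psi$ supported in $B(0,\frac12)$, and set $\phi_y=\psi(\cdot-y)\,\tilde w\;\theta\cdot b$. The kernel of $G^y$ is independent of $\phi_y$, so $\mathbb E[G^y\phi_y(0)]=0$. Integrating (3.2) over $y$, we find

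$$\big|\mathbb E[G(\tilde w\,\theta\cdot b)(0)]\big|\le C\varepsilon^4\,\mathbb E[G\tilde w(0)].$$

Since $G\mathcal L_\lambda w(0)=\mu Gw(0)-w(0)\ge-1$, it follows that

$$(\theta\cdot\lambda-C\varepsilon^4)\,\mathbb E[G\tilde w(0)]\le1,$$

with $C$ depending only on $d$. For large $c_0$ and $\ell'$ near $\ell$, the first factor is at least $\varepsilon^4$. Letting $\mu$ and $s$ tend to $0$ gives $E_0[\int_0^\infty e^{-\theta\cdot X_t}dt]\le\varepsilon^{-4}$.

After reaching the level $-L$ in direction $\ell'$, the diffusion stays within distance $1$ for a unit of time with probability at least $c$. This level is therefore reached with probability at most $C\varepsilon^{-4}e^{-\varepsilon^2L}$. □

REMARK 3.1. Centering the drift shows that Theorem 3.3 contains [12], Theorem 3.1. The order $\varepsilon^2$ cannot be lowered in any dimension $d\ge2$. Indeed, del Tenno ([8], Theorem 3.1 and its proof) constructs drifts bounded by $\varepsilon$, of fixed range, with zero velocity and a mean of exact order $\varepsilon^2$.

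**4. The dichotomy when $d\ge3$.**

4.1. *Main result and preliminaries.*

THEOREM 4.1. *Let $d\ge3$ and $\tau\in(0,1)$. There is $\varepsilon_0(d,K,R,\tau)>0$ such that, if (1.1) holds with $\varepsilon\le\varepsilon_0$, there is a unique $\lambda_c\in\mathbb R^d$ with the following properties.*

(i) *If $\lambda=\lambda_c$, then for $\mathbb P$-a.e. $\omega$ the processes $(n^{-1/2}X_{nt})_{t\ge0}$ converge in law under $P_{0,\omega}$ to a centered Brownian motion with deterministic, nondegenerate covariance.*

(ii) *If $\lambda\ne\lambda_c$, then $(T')|\ell$ holds for every unit vector $\ell$ with $\ell\cdot(\lambda-\lambda_c)\ge\tau|\lambda-\lambda_c|$.*

COROLLARY 4.2. *Under the same assumptions:*

(a) *If the law of $(a,b)$ is invariant under an orthogonal change of coordinates $O$, then $O\lambda_c=\lambda_c$. In particular, $\lambda_c=0$ if $(a(-\cdot),-b(-\cdot))$ has the law of $(a,b)$.*

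(b) *If $a=I$, then $|\lambda_c|\le c_0R\varepsilon^2$.*

(c) *The following are equivalent: $\lambda\neq\lambda_c$; $(T')$ holds in some direction; $X$ has a nonzero limiting velocity; $P_0[X_t\cdot\ell\to\infty]>0$ for some $\ell$.*

PROOF. Under (i), $\inf_tX_t\cdot\ell=-\infty$ almost surely for every $\ell$. This gives (c), and also the uniqueness of a vector satisfying (i) and (ii). Part (a) follows because $OX$ is the diffusion with parameter $O\lambda$. Part (b) follows from (1.2) and Theorem 3.3. □

We fix an exponent $p\ge40d$, whose value is specified in the Appendix. A *reference operator* is an operator with constant, deterministic coefficients

$$\mathcal A=\tfrac12A:D^2+\beta\cdot\nabla,\qquad |A-I|\le\tfrac1{100},\quad|\beta|\le2 .$$

When we work *at scale* $L\ge1$, lengths are measured in units of $L$, and a *solution* is a function $u$ such that $\mathcal L_\lambda[u(\cdot/L)]=0$. Given $L$ and $\mathcal A$, we define two errors.

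- $\mathsf e(y)$ is the supremum of $\sup_{B(y,1)}|u-h|$ over solutions $u$ in $B(y,2)$ with oscillation at most $1$. Here $h$ is $\mathcal A$-harmonic in $B(y,1)$ with the boundary values of $u$.
- $\mathsf n(y)$ is the supremum of $\sup_{B(y,4)}|u-h|$ over $\mathcal A$-harmonic functions $h$ in $B(y,8)$ with oscillation at most $1$. Here $u$ is the solution in $B(y,4)$ with the boundary values of $h$.

Both are stationary fields with values in $[0,1]$, determined by the coefficients in $B(y,4)$. By the maximum principle, any other approximant bounds them up to a factor $2$. We write $\bar{\mathsf e}$ and $\bar{\mathsf n}$ for the $L^p(\mathbb P)$ norms of their suprema over $B(0,1)$.

LEMMA 4.3. *For each $\varrho>0$ there is $\zeta(\varrho)>0$ such that $\mathsf n(y)\le\zeta(\varrho)$ implies the following. Let $D=B(z,s)\subset B(y,4)$ with $s\ge\varrho$, and let $\phi$ be $1$-Lipschitz. Then the expectations of $\phi$ at the exit point of $D$, for the diffusion and for the $\mathcal A$-diffusion started at $z$, differ by at most $\varrho$.*

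PROOF. Take $y=0$ and $\phi(z)=0$. Solve the Dirichlet problem for $\mathcal A$ with data $\phi$ in a slightly larger ball than $D$. By the Runge theorem for elliptic operators ([14], Theorem 4.4.5), the result is a uniform limit on $\overline D$ of entire $\mathcal A$-harmonic functions. So there is an $\mathcal A$-harmonic $h$ in $B(0,8)$ with $|h-\phi|<\varrho/4$ on $\partial D$.

This inequality persists for nearby $(\mathcal A,D,\phi)$ if we keep the values of $h$ on $\partial B(0,8)$. By compactness, we may assume $\operatorname{osc}h\le C(\varrho)$. The two expectations of $h$ at the exit point differ by at most $2C(\varrho)\mathsf n(0)$, and the claim follows. □

4.2. *The induction step.* We record some facts on reference operators with $|\beta|\le2/\Lambda$. For $|z|\le20\Lambda$, the fundamental solution satisfies $\Gamma(z)\le C|z|^{2-d}$ and $|\nabla\Gamma(z)|\le C|z|^{1-d}$. Let $h$ be $\mathcal A$-harmonic and bounded by $1$ in a ball of radius between $\Lambda$ and $8\Lambda$. Then $|D^jh|\le C(j)\Lambda^{-j}$ at distance at least $\Lambda/20$ from the boundary. Hence, after the radius is reduced by $\Lambda/2$,

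$$h\text{ is within }C\Lambda^2|\mathcal A-\mathcal A'|\text{ of an }\mathcal A'\text{-harmonic function} \tag{4.1}$$

for any other such operator $\mathcal A'$. Here $|\mathcal A-\mathcal A'|$ is the distance between the coefficients.

PROPOSITION 4.4. *Let $\Lambda\ge C(p)$. Assume that at scale $L$ we have $|A-I|\le\frac1{200}$, $|\beta|\le1/\Lambda$ and $\bar{\mathsf e}+\bar{\mathsf n}\le c_\Lambda$. Then there are $A',\beta'$ with $|A'-A|+|\beta'-\beta|\le C\bar{\mathsf e}$ such that the errors at scale $\Lambda L$, relative to $(A',\Lambda\beta')$, satisfy*

$$\begin{aligned}\bar{\mathsf e}'&\le\tfrac12\Lambda^{-1/4}\bar{\mathsf e}+C_\Lambda(\bar{\mathsf e}+\bar{\mathsf n})^2,\\ \bar{\mathsf n}'&\le\tfrac12\Lambda^{-1/4}\bar{\mathsf n}+C_\Lambda\bar{\mathsf e}+C_\Lambda(\bar{\mathsf e}+\bar{\mathsf n})^2 .\end{aligned}\tag{4.2}$$

*For fixed $L$, the pair $(A',\beta')$ depends continuously on $(\lambda,A,\beta)$.*

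PROOF. We work at scale $L$ throughout.

*Step 1: the new operator.* Let $g$ be the probability density proportional to $\chi(z\cdot A^{-1}z)\exp\{\beta\cdot A^{-1}z\}$. Here $\chi$ is a fixed smooth bump function such that $g$ is supported in $B(0,\frac12)$. Put $Su(x)=\int u(x+z)g(z)\,dz$.

If $\mathcal Ah=0$, then $w(z)=e^{\beta\cdot A^{-1}z}h(x+z)$ solves $A:D^2w=(\beta\cdot A^{-1}\beta)w$. Its average against $\chi(z\cdot A^{-1}z)$ is thus a fixed multiple of $w(0)$. Hence $Sh=h$. By the definition of $\mathsf e$, every solution $u$ in $B(x,2)$ therefore satisfies

$$|u-Su|(x)+|\mathcal ASu|(x)\le C\,\mathsf e(x)\operatorname*{osc}_{B(x,2)}u. \tag{4.3}$$

For $\phi\in C(\partial B(x,2))$, let $m_x[\phi]=\mathcal ASu(x)$, where $u$ is the solution with boundary values $\phi$. This functional is linear, and $|m_x[\phi]|\le C\mathsf e(x)\operatorname{osc}\phi$. For multi-indices with $|\alpha|\in\{1,2\}$, set

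$$F_\alpha(x)=\frac{m_x[(\cdot-x)^\alpha]}{\alpha!},\qquad \tilde F_\alpha=F_\alpha-\mathbb E[F_\alpha],\qquad \mathcal A'=\mathcal A-\sum_\alpha\mathbb E[F_\alpha]\,\partial^\alpha .$$

The fields $F_\alpha$ are stationary, have range of dependence at most $5$, and are bounded by $C\mathsf e$. Let $A',\beta'$ be the coefficients of $\mathcal A'$. They satisfy the stated bound. Their continuity follows from the stability of the Dirichlet problem and bounded convergence.

Let $\mathsf e_*,\mathsf n_*$ be the suprema of the errors over $B(0,10\Lambda)$. Then

$$\|\mathsf e_*\|_p\le C\Lambda^{d/p}\bar{\mathsf e},\qquad\|\mathsf n_*\|_p\le C\Lambda^{d/p}\bar{\mathsf n}. \tag{4.4}$$

Let $\mathcal T$ be the event that $\mathsf e+\mathsf n>\Lambda^{-8}$ at two points of $B(0,10\Lambda)$ at distance at least $20$. Covering by unit balls and using independence, we get

$$\mathbb P[\mathcal T]^{1/p}\le C_\Lambda(\bar{\mathsf e}+\bar{\mathsf n})^2. \tag{4.5}$$

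Off $\mathcal T$, there is a point $z$ such that $\mathsf e+\mathsf n\le\Lambda^{-8}$ in $B(0,10\Lambda)\setminus B(z,20)$.

Fix $x_0\in B(0,\Lambda)$ and write $B_s=B(x_0,s\Lambda)$. Let $\mathsf e',\mathsf n'$ be the new errors at this point. The bounds below are uniform in $x_0$.

*Step 2: averaging.* Let $u$ be a solution in $B_2$ with $0\le u\le1$. Let $h$ be $\mathcal A$-harmonic in $B_{1.9}$ with the boundary values of $Su$. By (4.3), $|u-h|\le C\Lambda^2\mathsf e_*$ in $B_{1.9}$. In $B_{1.8}$ we have $Su-h=S(u-h)$, so the first two derivatives of $Su-h$ obey the same bound. We write $\mathcal ASu(x)=m_x[h]+m_x[u-h]$ and expand $h$ to second order at $x$. This gives, in $B_{1.8}$,

$$\mathcal A'Su=\sum_\alpha\tilde F_\alpha\,\partial^\alpha h+O\big(\Lambda^{-3}\mathsf e_*+\Lambda^2\mathsf e_*(\mathsf e_*+\bar{\mathsf e})\big). \tag{4.6}$$

Let $\Gamma$ be the fundamental solution of $-\mathcal A'$. Define

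$$\Theta=\max_\alpha\ \sup_\phi\ \sup_{|x|\le3\Lambda}|\Gamma*(\tilde F_\alpha\phi)(x)|,$$

where $\phi$ runs over the smooth functions supported in $B(0,3\Lambda)$ with $|D^j\phi|\le\Lambda^{-j}$ for $0\le j\le d+1$. Take a cutoff $\psi$ at scale $\Lambda$, equal to $1$ on $B_{1.5}$ and supported in $B_{1.8}$. The functions $c\Lambda\psi\,\partial^\alpha h$ are admissible in $\Theta$, and $Su+\Gamma*(\psi\mathcal A'Su)$ is $\mathcal A'$-harmonic in $B_{1.5}$. In that ball, the oscillation in (4.3) is at most $C/\Lambda+C\Lambda^2\mathsf e_*$. Therefore

$$\mathsf e'\le C\Lambda^{-1}(\Theta+\mathsf e_*)+C\Lambda^4\mathsf e_*(\mathsf e_*+\bar{\mathsf e}). \tag{4.7}$$

To estimate $\Theta$, expand $\phi$ in a Fourier series on $(-4\Lambda,4\Lambda)^d$. The coefficient of index $\xi\in\mathbb Z^d$ is at most $C(1+|\xi|)^{-d-1}$. It therefore suffices to bound, uniformly in $\xi$, the function

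$$W(x)=\int_{B(0,3\Lambda)}\Gamma(x-y)\tilde F_\alpha(y)e^{i\pi\xi\cdot y/(4\Lambda)}\,dy .$$

Split the integral into unit cubes, and the cubes into a bounded number of families with independent, centered contributions. The Marcinkiewicz–Zygmund inequality gives, for $|x|\le4\Lambda$,

$$\|W(x)\|_p+\|\nabla W(x)\|_p\le C(p)\bar{\mathsf e}\Big(\sum_{y\in\mathbb Z^d,\ |y|\le8\Lambda}(1+|y|)^{4-2d}\Big)^{1/2}\le C(p)\Lambda^{1/2}\bar{\mathsf e},$$

since $d\ge3$. Morrey's inequality on unit balls now yields

$$\|\Theta\|_p\le C(p)\Lambda^{1/2+d/p}\,\bar{\mathsf e}. \tag{4.8}$$

*Step 3: one bad region.* Suppose that $\mathsf e_*>\Lambda^{-5}$ and that $\mathcal T$ fails. If $z\notin B_{1.6}$, then (4.3) shows that $u$ is within $C\Lambda^{-6}$ of an $\mathcal A$-harmonic function in $B_{1.5}$. If $z\in B_{1.6}$, let $o$ be the oscillation of $u$ in $B(z,22)$. By (4.3) and the bound on the fundamental solution,

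$$|u-h|(y)\le C\Lambda^{-6}+C\,\mathsf e_*\,o\,(1+|y-z|)^{2-d}\qquad\text{in }B_{1.9}.$$

For $22\le s\le\Lambda/10$, the maximum principle in $B(z,s)$ then gives

$$o\le\operatorname*{osc}_{\partial B(z,s)}u\le Cs/\Lambda+C\Lambda^{-6}+Cs^{2-d}o .$$

Taking for $s$ a large constant, we obtain $o\le C/\Lambda$. In both cases, $u$ is within $C\mathsf e_*/\Lambda$ of an $\mathcal A$-harmonic function in $B_{1.5}$. We may assume $\bar{\mathsf e}\le\Lambda^{-8}$, and then (4.1) gives $\mathsf e'\le C\mathsf e_*/\Lambda$.

When $\mathsf e_*\le\Lambda^{-5}$ we use (4.7) instead. In all cases,

$$\mathsf e'\le C\Lambda^{-1}(\Theta+\mathsf e_*+\bar{\mathsf e})+1_{\mathcal T}.$$

With (4.4), (4.5) and (4.8), this proves the first line of (4.2) for large $\Lambda$.

*Step 4: the second error.* Suppose again that $\mathcal T$ fails. By (4.1), an $\mathcal A'$-harmonic function in $B_8$ with values in $[0,1]$ is within $C_\Lambda\bar{\mathsf e}$ of an $\mathcal A$-harmonic function $h$ in $B_{7.5}$. Choose $D\in\{B_5,B_7\}$ such that the layer $\{y\in D:\operatorname{dist}(y,\partial D)\le2\}$ avoids $B(z,20)$. Let $u$ be the solution in $D$ with the boundary values of $h$. Put $w=u-h$, and let $M$ and $M_0$ be the suprema of $|w|$ over $D$ and over the layer.

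Outside the layer, $|w-Sw|\le C\mathsf e_*$ by (4.3). The random walk with step density $g$ enters the layer after at most $C_\Lambda$ steps on average. Hence $M\le M_0+C_\Lambda\mathsf e_*$.

Let $y$ be in the layer, and let $T$ be the exit time from $D\cap B(y,4)$. In $B(y,4)$, the function $h$ is within $C\mathsf n_*/\Lambda$ of a solution. So $w(y)$ differs from the expectation of $w(X_T)$ by at most $C\mathsf n_*/\Lambda$. Since $\mathsf n(y)\le\Lambda^{-8}$, Lemma 4.3 shows that the diffusion exits $B(y,4)$ outside $\overline D$ with probability at least $c$. On this event $w(X_T)=0$. Thus $M_0\le(1-c)M+C\mathsf n_*/\Lambda$. Combining the two inequalities, we get

$$\mathsf n'\le C\Lambda^{-1}\mathsf n_*+C_\Lambda(\mathsf e_*+\bar{\mathsf e})+1_{\mathcal T}.$$

The second line of (4.2) follows from (4.4) and (4.5). □

4.3. *The critical drift.* Fix $\Lambda$ large, and let $L_k=\Lambda^k$. Start from $(A_0,\beta_0)=(I,\lambda)$, and apply Proposition 4.4 repeatedly with $(A_{k+1},\beta_{k+1})=(A_k',\Lambda\beta_k')$. We stop at

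$$k_*(\lambda)=\inf\{k\ge0:|\beta_k|>1/\Lambda\}.$$

Write $\mathsf e_k,\mathsf n_k$ for the errors at scale $L_k$. When $k_*>0$, the interior Schauder estimates and the maximum principle give $\mathsf e_0+\mathsf n_0\le C\varepsilon$. For a small constant $c_\Lambda$, (4.2) shows that $s_k=\bar{\mathsf e}_k+c_\Lambda\bar{\mathsf n}_k$ satisfies

$$s_{k+1}\le\tfrac34\Lambda^{-1/4}s_k+C_\Lambda s_k^2 .$$

For small $\varepsilon$, the hypotheses of the proposition therefore persist by induction, and for all $k<k_*$,

$$\bar{\mathsf e}_k+\bar{\mathsf n}_k+|A_{k+1}-A_k|+|\Lambda^{-1}\beta_{k+1}-\beta_k|\le C_\Lambda\varepsilon L_k^{-1/4}. \tag{4.9}$$

With $\delta_k=\varepsilon^{1/2}L_k^{-1/8}$, Chebyshev's inequality gives

$$\mathbb P\Big[\sup_{B(0,10\Lambda)}(\mathsf e_k+\mathsf n_k)>\delta_k\Big]\le C_\Lambda\delta_k^{\,p}. \tag{4.10}$$

We call $\lambda$ *critical* if $k_*(\lambda)=\infty$. In that case $v_k=\beta_k/L_k$ tends to $0$. Summing (4.9), we find a matrix $A_\infty$ such that

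$$|\beta_k|+|A_k-A_\infty|\le C_\Lambda\varepsilon L_k^{-1/4}\le\delta_k. \tag{4.11}$$

In particular, $|\lambda|\le C_\Lambda\varepsilon$.

LEMMA 4.5. *There is a critical $\lambda$.*

PROOF. Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,\frac1{4\Lambda}]$ and to $0$ on $[\frac1{2\Lambda},\infty)$. Define

$$\Psi(\lambda)=\lambda+\sum_{k<k_*}(v_{k+1}-v_k)\prod_{j\le k}\chi(|\beta_j|).$$

Each term, extended by zero, is continuous in $\lambda$ and bounded by $C_\Lambda\varepsilon L_k^{-5/4}$. By Brouwer's theorem, $\Psi$ has a zero. Suppose that at this zero there is a first $k$ with $|\beta_k|>\frac1{4\Lambda}$. Then $|\Psi(\lambda)-v_k|\le C_\Lambda\varepsilon L_k^{-5/4}<|v_k|$, a contradiction. □

From now on $\lambda_c$ is a fixed critical value, and unprimed quantities refer to it. We return to the original unit of length. The next lemma is the excess decay argument of [1, 2].

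LEMMA 4.6. *Let $0\le J\le k$, and assume that $\mathsf e_j(y/L_j)\le\delta_j$ for $J<j\le k$. Let $\mathcal L_{\lambda_c}u=0$ in $B(y,2L_k)$. For $q\in\mathbb R^d$, put*

$$s=L_k^{-1}\operatorname*{osc}_{B(y,2L_k)}(u-q\cdot x)+\varepsilon^{1/2}|q| .$$

*Then $\operatorname{osc}_{B(y,2L_j)}(u-q\cdot x)\le C_\Lambda sL_j$ for $J\le j\le k$. If $J=0$, then also $|\nabla u-q|\le C_\Lambda s$ in $B(y,1)$.*

PROOF. Let $L_jE_j$ be the uniform distance in $B(y,2L_j)$ from $u$ to the affine functions, and let $q_j$ be the slope of a best approximant. Then

$$E_k+|q_k-q|\le Cs,\qquad|q_{j-1}-q_j|\le C\Lambda E_j .$$

For $j>J$, consider $u/L_j$ at scale $L_j$. In the unit ball it is within $C\delta_j(E_j+|q_j|)$ of a function $h$ that is harmonic for $(A_j,\beta_j)$. The difference between $h$ and the affine approximant solves the same equation with right-hand side $-\beta_j\cdot q_j$. The interior $C^2$ estimate and (4.11) give

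$$E_{j-1}\le C\Lambda^{-1}E_j+C\Lambda\delta_j(E_j+|q_j|).$$

Summing over $j$, we see that $\Sigma=\sum_{j=J}^kE_j$ satisfies $\Sigma\le Cs+C_\Lambda\varepsilon^{1/2}(|q|+s+\Sigma)$. Hence $\Sigma+\max_j|q_j-q|\le C_\Lambda s$, which proves the first claim. For the second, apply the interior gradient estimate to $u-q_0\cdot x$, using $|\lambda_c+b|\le C_\Lambda\varepsilon$. □

We will use the following almost linear solutions. For a unit vector $\ell$, put

$$\kappa=\frac{2\,\ell\cdot\beta_k}{\ell\cdot A_k\ell},\qquad h(y)=\frac{1-e^{-\kappa\ell\cdot y}}{\kappa},$$

with $h(y)=\ell\cdot y$ if $\kappa=0$. This function is harmonic for $(A_k,\beta_k)$. Let $u_k$ be the solution in $B(0,4L_k)$ with boundary values $L_kh(\cdot/L_k)$. Then

$$|u_k-L_kh(\cdot/L_k)|\le CL_k\mathsf n_k(0),\qquad|u_k-\ell\cdot x|\le CL_k(\mathsf n_k(0)+|\beta_k|). \tag{4.12}$$

4.4. *Proof of Theorem 4.1(ii).* In this subsection, primes refer to a second parameter $\lambda'=\lambda_c+\eta$ with $\eta\ne0$.

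PROPOSITION 4.7. *Let $\ell\cdot\eta\ge\frac\tau2|\eta|$ and $2\le k<k_*(\lambda')$. If $\varepsilon$ is small, there is a number $m\in[c,C]$ such that*

$$m\,\ell\cdot\beta_k'\ge c\tau|\eta|-C_\Lambda\varepsilon L_k^{-1/4}. \tag{4.13}$$

PROOF. Write $L=L_k$, $D=B(0,L/3)$ and $u=u_k$. We run the $\lambda'$-diffusion and estimate the mean increase of $u$ in two ways.

*Step 1: cutting the path.* Divide $\mathbb R^d$ into cubic cells of diameter $\frac14$, labeled by their centers $y$. We keep the cells that meet $D$. For $1\le j\le k$, call $y$ *$j$-bad* if

$$\mathsf e_j(y/L_j)>\delta_j\quad\text{or}\quad\mathsf n_j'(y/L_j)>\delta_j .$$

This event depends on the environment in $B(y,4L_j)$ and has probability at most $C_\Lambda\delta_j^p$. If $y$ is not $j$-bad for any $j$, call it *good* and set $r(y)=1$. Otherwise set $r(y)=L_{J+1}$, where $J$ is its largest bad level.

Let $\mathcal G$ be the event that $\mathsf n_k(0),\mathsf n_k'(0)\le\delta_k$ and that no cell is $(k-1)$-bad or $k$-bad. Then $\mathbb P[\mathcal G^c]\le C_\Lambda L^d\delta_k^p$. Fix $\omega\in\mathcal G$, so that $r(y)\le L/\Lambda$ for all $y$.

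A *step* from a point $z$ in the cell $y$ runs until the exit from $B(z,r(y)/4)$. Starting at $0$, we perform steps until $D$ has been exited. Let $\sigma$ be the end of the last step, and let $N\ge cL$ be the number of cells visited before $T_D$.

If $y$ is good, then (4.12) and Lemma 4.6 give $\mathcal L_{\lambda'}u=\eta\cdot\nabla u\ge\frac\tau4|\eta|$ in $B(y,1)$. A step from a good cell thus increases $u$ by at least $c\tau|\eta|$ on average.

If $y$ is bad and $r=r(y)$, the same lemma gives $\operatorname{osc}_{B(y,2r)}u\le C_\Lambda r$. By Lemma 3.2, the step changes $u$ by at most $C_\Lambda|\eta|r^{d+1}$ on average.

Finally, a step from $y$ meets at most $Cr(y)^d$ cells. Therefore

$$E'_{0,\omega}[u(X_\sigma)]-u(0)\ge c\tau|\eta|\,E'_{0,\omega}[N]-C_\Lambda|\eta|\sum_{y\text{ bad}}r(y)^{d+1}V(y), \tag{4.14}$$

where $V(y)$ is the quenched expected number of steps from the cell $y$.

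*Step 2: bad cells are rarely revisited.* We claim that after a step from a bad cell $y$, the diffusion returns to this cell before $T_D$ with probability at most $\frac12$.

Let $r=r(y)$ and $\psi(z)=|z-y|^{-1/2}$. For $r/100\le|z-y|\le L$, let $L_i$ be the smallest scale that is at least $\max(r,|z-y|)$. Then $y$ is not $i$-bad. We have $d\ge3$, $|A_i'-I|\le\frac1{100}$ and $|\beta_i'|\le1/\Lambda$. A direct computation thus gives, in $B(z,|z-y|/2)$,

$$\big(\tfrac12A_i':D^2+L_i^{-1}\beta_i'\cdot\nabla\big)\psi\le-c|z-y|^{-5/2}.$$

By Lemma 4.3 with $\varrho=c_\Lambda$, the expectation of $\psi$ at the exit point of this ball is at most $\psi(z)$.

So $\psi$ is a supermartingale along the successive exits from such balls, as long as $r/100\le|z-y|\le L$. This chain starts at distance at least $r/5$ from $y$. It must enter $B(y,r/100)$ before the diffusion can return to the cell. This has probability at most $20^{-1/2}$, which proves the claim.

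*Step 3: averaging.* Let $H_j(y)$ be the quenched probability of hitting $\overline B(y,5L_j)$ before $T_D$. By Step 2, $V(y)\le2H_j(y)$ for every bad $y$ and every $j$. The variable $H_j(y)$ is determined by the environment outside $B(y,5L_j)$, so it is independent of the event that $y$ is $j$-bad. Moreover, $\sum_yH_j(y)\le CL_j^dE'_{0,\omega}[N]$. Hence

$$\mathbb E\Big[\sum_{y\text{ bad}}r(y)^{d+1}V(y);\,\mathcal G\Big]\le C_\Lambda\sum_jL_j^{2d+1}\delta_j^p\,E_0'[N]\le C_\Lambda\varepsilon\,E_0'[N].$$

Also $E_0'[N;\mathcal G^c]\le C_\Lambda L^{2d}\delta_k^p\le C_\Lambda\varepsilon$. For small $\varepsilon$, (4.14) therefore gives

$$\mathbb E\big[E'_{0,\omega}[u(X_\sigma)]-u(0);\,\mathcal G\big]\ge c\tau|\eta|L. \tag{4.15}$$

*Step 4: comparison with $\beta_k'$.* Define $\kappa',h',u_k'$ as in (4.12), for the parameter $\lambda'$. We have $\ell\cdot y-h'(y)=\kappa'Q(y)$, where $Q(y)$ is comparable to $(\ell\cdot y)^2$ in the unit ball. Since $u_k'(X)$ is a martingale up to time $\sigma$, on $\mathcal G$ we get

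$$E'_{0,\omega}[u(X_\sigma)]-u(0)=\kappa'L\,E'_{0,\omega}[Q(X_\sigma/L)]+O\big(L(\mathsf n_k(0)+\mathsf n_k'(0)+|\beta_k|)\big).$$

On $\mathcal G$, the expectation of $Q$ lies in $[c,C]$, by Lemma 4.3 and the bound $|X_\sigma-X_{T_D}|\le L/\Lambda$. We integrate over $\mathcal G$ and use (4.9), (4.11) and (4.15) to obtain (4.13). □

We can now prove (ii). Let $\ell\cdot\eta\ge\tau|\eta|$. If $|\eta|\ge2(|\lambda_c|+\varepsilon)/\tau$, then (1.2) applies. Otherwise $|\lambda'|\le C_\Lambda\varepsilon/\tau$, so $k_*(\lambda')\ge3$ for small $\varepsilon$.

The parameter $\lambda'$ is not critical: if it were, (4.11) would give $\beta_k'\to0$, contradicting (4.13). Take $k=k_*(\lambda')-1$. By (4.9), $|\beta_k'|\ge\frac12\Lambda^{-2}$. The unit vector proportional to $\ell-\frac\tau4\beta_k'/|\beta_k'|$ satisfies the hypothesis of Proposition 4.7. It follows that

$$\ell\cdot\beta_k'\ge\tfrac\tau4|\beta_k'|-C_\Lambda\varepsilon\ge s,\qquad\text{where }s=\frac{\tau}{10\Lambda^2}.$$

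The reference operator $(A_k',\beta_k')$ applied to $w(y)=e^{-s\ell\cdot y/2}$ is then at most $-\frac14s^2w$. For the reference diffusion started at $0$, the expectation of $w$ at the exit from the unit ball is thus at most $1-cs^2$.

Take $r=L_k$ and $\theta=s\ell/(2L_k)$ in Proposition 2.1. By Lemma 4.3, there are $\gamma,\zeta>0$, depending only on $d$ and $s$, such that $\varphi_r(x)\le e^{-\gamma}$ whenever $\mathsf n_k'(x/r)\le\zeta$. By (4.9), the probability in (2.2) is at most $(C_\Lambda\varepsilon r^{-1/4}/\zeta)^p$. This is smaller than $\delta(\gamma)r^{-2d}$ for small $\varepsilon$, uniformly in $k$. Hence $(T')|\ell$ holds. □

4.5. *Proof of Theorem 4.1(i).* Let $\lambda=\lambda_c$. Let $r_*$ be the smallest $L_j$ such that $\mathsf e_i+\mathsf n_i\le\delta_i$ on $B(0,10\Lambda)$ for all $i\ge j$. By (4.10),

$$\mathbb P[r_*>t]\le C_\Lambda t^{-p/8}. \tag{4.16}$$

*Step 1: harmonic coordinates.* For $r_*\le L_j\le L_k$, (4.12) and Lemma 4.6 with $q=0$ give

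$$\operatorname*{osc}_{B(0,2L_j)}(u_{k+1}-u_k)\le C_\Lambda L_jL_k^{-1/8}.$$

So $u_k-u_k(0)$ converges locally uniformly. Letting $\ell$ run through a basis, we obtain $\Phi:\mathbb R^d\to\mathbb R^d$ with

$$\mathcal L_{\lambda_c}\Phi=0,\qquad\Phi(0)=0,\qquad|\Phi(x)-x|\le C_\Lambda(r_*+|x|)^{7/8}. \tag{4.17}$$

Lemma 4.6 also shows that entire solutions of sublinear growth are constant. Thus $\Phi$ is unique, and $\nabla\Phi$ is stationary. The gradient estimate gives $|\nabla\Phi(0)|\le C_\Lambda r_*$, which belongs to $L^4(\mathbb P)$.

*Step 2: hitting probabilities.* We show that

$$P_{x,\omega}[H_{\overline B(0,1)}<\infty]\le C(r_*/|x|)^{d-2}. \tag{4.18}$$

Let $\psi(z)=(z\cdot A_\infty^{-1}z)^{1-d/2}$ and $\tilde\psi(z)=\psi(z)(z\cdot A_\infty^{-1}z)^{-1/32}$. For the operator $\frac12A_\infty:D^2$, the function $\psi$ is harmonic away from $0$, and $\tilde\psi$ is a strict subsolution.

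From a point $z$ with $10L_j\le|z|<10L_{j+1}$ and $L_j\ge r_*$, run the diffusion until it exits $B(z,L_j)$. By (4.11) and the definition of $\mathsf n_j$, the mean change of $\psi$ is at most $C\delta_j\psi(z)$. By (4.11) and Lemma 4.3, the mean increase of $\tilde\psi$ is at least $c_\Lambda L_j^{-1/16}\psi(z)$.

For small $\varepsilon$, $\psi-\frac12\tilde\psi$ is therefore a supermartingale along these exits until they enter $B(0,10r_*)$. They do so at distance at least $9r_*$ from the origin. In this region the function is comparable to $|z|^{2-d}$, and (4.18) follows.

*Step 3: the invariant measure.* The following lemma is proved in the Appendix.

LEMMA 4.8. *The variable $g_*=\sup_xE_{x,\omega}[\int_0^\infty1_{B(0,1)}(X_t)\,dt]$ belongs to $L^4(\mathbb P)$.*

With (4.16), this shows that $M=g_*r_*^{d-2}$ belongs to $L^2(\mathbb P)$. By (4.18), the expected time spent in $B(y,1)$ under $P_{0,\omega}$ is at most $CM(t_y\omega)(1+|y|)^{2-d}$. With $T=T_{B(0,L)}$, define a measure on $\Omega$ by

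$$\nu_L(f)=L^{-2}E_0\Big[\int_1^{T+1}f(t_{X_s}\omega)\,ds\Big].$$

For $f\ge0$, let $\bar f(\omega)=\int e^{-c|z|^2}f(t_z\omega)\,dz$. The Markov property and the Gaussian upper bound on the transition density at time $1$ give

$$\nu_L(f)\le CL^{-2}\int_{|y|\le L+1}(1+|y|)^{2-d}\,dy\ \mathbb E[M\bar f]\le C\|M\|_2\|f\|_2 .$$

The densities of the $\nu_L$ are thus bounded in $L^2(\mathbb P)$. Let $\nu$ be a weak subsequential limit as $L\to\infty$.

Shifting the time interval by $t$ changes $\nu_L(f)$ by at most $2t\|f\|_\infty/L^2$. So $\nu$ is invariant for the process $t_{X_s}\omega$. To see that $\nu\ne0$, take $f=|\nabla\Phi(0)|^2\in L^2(\mathbb P)$. By (4.17) and Fatou's lemma,

$$\nu(f)\ge c\liminf_{L\to\infty}L^{-2}E_0\big[|\Phi(X_{T+1})-\Phi(X_1)|^2\big]\ge c .$$

Normalize $\nu$ to a probability $\mathbb Q$. The transition densities are positive and $\mathbb P$ is ergodic under the shifts. By the standard argument (see [18]), the invariant measure $\mathbb Q\ll\mathbb P$ is then equivalent to $\mathbb P$ and ergodic for $t_{X_s}\omega$.

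*Step 4: conclusion.* By the ergodic theorem, the bracket of the continuous martingale $\Phi(X_t)$, divided by $t$, converges $P_0$-a.s. to

$$\Sigma=E_{\mathbb Q}\big[(\nabla\Phi\;a\;\nabla\Phi^{\top})(0)\big].$$

This matrix is nondegenerate, because by (4.17) no component $\ell\cdot\Phi$ is constant. The martingale central limit theorem gives the quenched invariance principle for $\Phi(X)$. Since $\Phi(x)-x=o(|x|)$, it holds for $X$ as well. □

## APPENDIX

**A.1. Proof of Lemma 4.8.** Let $\vartheta=\inf_{|x|=2}P_{x,\omega}[H_{\overline B(0,1)}=\infty]$. Counting excursions gives $g_*\le C/\vartheta$. We show that, for large $u$,

$$\mathbb P[\vartheta<e^{-u/8}]\le C_\Lambda ue^{-u}, \tag{A.1}$$

which implies the lemma. We do so by building an escape route through good regions of increasing size.

For $\rho=2^j$, call a point $y\in d^{-1/2}\rho\,\mathbb Z^d$ *$j$-good* if, for all $z,z'\in B(y,2\rho)$,

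$$P_{z,\omega}\big[H_{B(z',\rho/2)}<T_{B(y,7\rho)}\big]\ge c_1 .$$

Choose $k$ with $2\rho\le L_k<2\Lambda\rho$. When $|z-z'|\ge\rho/2$, apply Lemma 4.3 at scale $L_k$ to the ball $B(z,|z-z'|)$. This shows that, for a suitable $c_1=c_1(d)$, the point $y$ is $j$-good as soon as $\mathsf n_k(y/L_k)\le c_\Lambda$. By (4.9), for small $\varepsilon$, it fails to be $j$-good with probability at most $2^{-jp/4}$. This event depends only on the environment in $B(y,7\rho)$.

Let $\theta\in(0,\frac12)$ and $C_1\ge100$ be constants to be chosen. For $j_0\le j\le j_1$, where $j_0=\lceil\frac14\log_2u\rceil$ and $j_1=\lceil\theta u\rceil$, put

$$N_j=C_1\sqrt{u/j},\qquad V_j=B(3N_j2^j\ell,\ N_j2^j),$$

with $\ell$ a fixed unit vector. Call a segment from $V_j$ to $V_{j+1}$ *open* if all lattice points within distance $2^j$ of it are $j$-good.

Choose the two endpoints independently and uniformly. Each fixed convex combination of them has density at most $C(N_j2^j)^{-d}$. The segment therefore passes within $2^j$ of a given point with probability at most $CN_j^{1-d}\le CN_j^{-2}$. So it is open with probability at least $\frac{15}{16}$, provided that at most $cN_j^2$ lattice points of $B(0,9N_j2^j)$ fail to be $j$-good.

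If there are more such points, a fixed fraction of them lie at mutual distances at least $15\cdot2^j$. We have $N_j^d\le C_1^d2^{2dj}$ and $p\ge40d$. By independence, for large $u$, this event has probability at most

$$\big(CN_j^d2^{-jp/4}\big)^{cN_j^2}\le e^{-cjN_j^2}\le e^{-u},$$

once $C_1=C_1(d)$ is large.

Suppose that none of these events occurs. For each $j<j_1$, at least three quarters of the points of $V_j$ are then joined by open segments to at least three quarters of $V_{j+1}$. We can thus choose $x_j\in V_j$ recursively so that every segment $[x_j,x_{j+1}]$ is open.

By the tube estimate, the diffusion goes from $\partial B(0,2)$ to within distance $1$ of $x_{j_0}$, avoiding $\overline B(0,1)$, with probability at least $\exp\{-Cu^{3/4}\}$. It then follows the $j$th segment, through points spaced by at most $2^{j-1}$, with probability at least $c_1^{CN_j}$. While doing so it stays within $8\cdot2^j$ of the segment, and hence away from $\overline B(0,1)$. If $r_*\le2^{j_1/2}$, then by (4.18) it afterwards avoids $\overline B(0,1)$ forever with probability at least $\frac12$. Since $\sum_jN_j\le C\sqrt\theta\,u$, we obtain

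$$\vartheta\ge\tfrac12\exp\{-Cu^{3/4}-C\sqrt\theta\,u\}.$$

The constants here do not depend on $p$ or $\Lambda$. We fix $\theta$ so small that the right-hand side is at least $e^{-u/8}$ for large $u$, and we then fix $p=\max(40d,32/\theta)$. By (4.16), $\mathbb P[r_*>2^{j_1/2}]\le C_\Lambda e^{-u}$. This proves (A.1). □
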